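\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\def\real{\mathbb{R}}
\def\E{\mathbb{E}}
\def\Prob{\mathbb{P}}
\def\supp{\operatorname{supp}}
\def\Lip{\operatorname{Lip}}
\def\Diff{\operatorname{Diff}^\infty}
\def\PH{\mathcal{PH}}
\def\VV{\mathcal{V}}
\def\NN{\mathcal{N}}
\def\AAA{\mathcal{A}}
\def\YY{\mathcal{Y}}

\begin{document}
\title[Linear response for typical attractors]{Linear response for typical partially hyperbolic attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that linear response holds at almost every (in the sense of prevalence) $C^\infty$ absolutely partially hyperbolic attractor whose strong unstable bundle has dimension at least two. More generally, it holds almost everywhere if the unstable Jacobian exceeds the square of the largest central expansion. The perturbation is an arbitrary smooth family, and the derivative is given by Ruelle's series. The centre may have any dimension, exponents of both signs, and homoclinic tangencies. Without the inequality, the response is still H\"older with an exponent larger than $1/2$. The proof requires a rate of mixing for almost every such attractor, dissipative or not, which we obtain from an estimate on loss of memory at high frequencies.
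\end{abstract}
\maketitle

\section{Introduction}

The statistics of the observable orbits of a chaotic diffeomorphism $f$ are governed by its SRB measures. (Here, an SRB measure is an invariant probability measure whose basin has positive volume.) Let $f_t$ be a smooth family through $f=f_0$, with SRB measures $\mu_t$. The \emph{linear response} problem asks whether $t\mapsto\int\phi\,d\mu_t$ has a derivative at $0$ for smooth $\phi$, and whether this derivative equals
\begin{equation}\label{ruelle}
\sum_{n=0}^\infty\int X(\phi\circ f^n)\,d\mu_0\,,\qquad X=\partial_tf_t|_{t=0}\circ f^{-1}\,.
\end{equation}
Ruelle \cite{R1} proved this for uniformly hyperbolic attractors, which are structurally stable. The central question since then has been what happens in the presence of bifurcations.

In dimension one, bifurcations can destroy the response. Baladi and Smania \cite{BS1,BS2} proved linear response for piecewise expanding unimodal maps along families tangent to the topological class, and showed that it can fail in transversal directions. See \cite{BS3,BBS} for smooth unimodal maps. Higher-dimensional systems are singled out as an open direction in \cite{BS2}. There the picture is expected to be different: Ruelle \cite{R2,R3} has argued that, in high enough dimension, linear response can survive tangencies between stable and unstable manifolds.

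Partially hyperbolic diffeomorphisms are the natural class in which to test this. Dolgopyat \cite{D2} proved linear response at rapidly mixing maps whose centre is isometric. He asked in \cite[Question 13.3]{D1} about maps with a mostly contracting centre. Zhang \cite{Zh} showed that the response of such a map can have an arbitrarily small H\"older exponent. He also proved smooth response near stably ergodic circle extensions of linear expanding circle maps. Finiteness of the set of SRB measures is known under hypotheses on the central expansion, see e.g.\ \cite{BV,ABV,COSY}. Tsujii and Zhang \cite{TZ} recently obtained uniqueness and exponential mixing near time-one maps of generic conservative Anosov flows in dimension three.

In this article we prove that linear response is typical, with no assumption on the geometry of the centre or on the signs of its exponents. Consider an attractor with a splitting $E^u\oplus E^{cs}$, where $E^u$ is expanded at rate at least $\lambda$, with Jacobian at least $J$, and $E^{cs}$ is expanded at rate at most $\sigma<\lambda$. Our main result (Theorem~\ref{main}) says that \emph{almost every such map with $\sigma^2<J$ has linear response, given by \eqref{ruelle}, along every smooth family passing through it.} The inequality $\sigma^2<J$ is automatic if $\dim E^u\ge2$. No tangency to a topological class is required. If $f$ has a single SRB measure, no parameters $t$ have to be excluded. If it has several, each one responds separately. When $\sigma^2\ge J$, we get every H\"older exponent below $\log J/(2\log\sigma)$.

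Section~\ref{defs} describes the random smooth perturbation which defines ``almost every''. It is chosen once and for all, so the dynamics is deterministic. However, an orbit which visits a small cell only once sees the perturbation in that cell as noise. We deduce that fast oscillations of the initial density along $E^{cs}$ are forgotten, even if the final position is observed with exponential precision (Proposition~\ref{memory}). This is the main new estimate.

In Section~\ref{srb} we convert it into a stretched exponential rate of mixing (Theorem~\ref{mixing}). The inequality $\sigma^2<J$ plays no role there. It appears in Section~\ref{resp}. At time $n$, an unstable disc splits into at least about $J^n$ pieces, each of which amplifies a central displacement by at most $\sigma^n$. We prove square-root cancellation among the pieces (Lemma~\ref{sqrt}). Two consequences of the main theorem are Kubo's formula for dissipative perturbations of typical conservative maps (Corollary~\ref{kubo}), and linear response at almost every parameter of a typical family (Corollary~\ref{families}).

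Several tools are borrowed. Small-scale generic perturbations were used by Tsujii \cite{Ts} for partially hyperbolic surface endomorphisms, and random roof functions by Gossart \cite{Go}. Compensating a displacement of the initial point by a shift of the noise is familiar from Hairer and Mattingly \cite{HM}. The decomposition into cones of frequencies follows Baladi and Tsujii \cite{BT}, and the compactness argument of Section~\ref{srb} is modelled on \cite{LLY}. Section~\ref{defs} adapts Lempel--Ziv parsing, the cavity (or leave-one-out) method, and Herbst's argument for concentration.

We do not prove that the exceptional set is nowhere dense, nor that the threshold $\sigma^2=J$ is optimal. We need a uniformly expanding direction, so the H\'enon family itself is not covered.

\section{Definitions and notations -- Loss of memory at high frequencies}\label{defs}

\subsection{Formal definitions}

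Let $M$ be a closed connected Riemannian manifold of dimension $d$, with normalised volume $m$. Smooth means $C^\infty$. We write $\nu(u)=\int u\,d\nu$. Fix $1\le d_u<d$ and a nonempty open set $U\subset M$, possibly $U=M$.

Let $\PH(U)$ be the set of $f\in\Diff(M)$ with $f(\overline U)\subset U$ and the following property. Over $\Lambda_f=\bigcap_{n\ge0}f^n(U)$ there is a continuous invariant splitting $E^u\oplus E^{cs}$ with $\dim E^u=d_u$, and there are $n\ge1$ and $1<\sigma<\lambda\le J$ such that, everywhere on $\Lambda_f$,
\begin{equation}\label{ph}
\|Df^n|_{E^{cs}}\|<\sigma^n\,,\qquad\|(Df^n|_{E^u})^{-1}\|<\lambda^{-n}\,,\qquad|\det Df^n|_{E^u}|>J^n\,.
\end{equation}
These conditions are $C^1$ open. We put
\[
s(f)=\sup\frac{\log J}{2\log\sigma}\,,
\]
the supremum being over the constants for which \eqref{ph} holds. One can take $J=\lambda^{d_u}$, so $s(f)>d_u/2$.

The SRB measures of $f\in\PH(U)$ are understood to be those whose basin meets $U$ in positive volume. A \emph{$u$-state} is an invariant probability measure on $\Lambda_f$ with absolutely continuous conditional measures on the leaves tangent to $E^u$. We use the following classical facts (\cite{PS}, \cite[\S11.2]{BDV}, \cite{HPS}).
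\begin{itemize}
\item[(U1)] If $\nu\ll m$ is a probability measure on $U$, every limit point of $\frac1n\sum_{l<n}f^l_*\nu$ is a $u$-state. In particular $u$-states exist, and SRB measures are $u$-states. Almost every ergodic component of a $u$-state is a $u$-state.
\item[(U2)] The conditional density of any $u$-state on the plaque through $y$ is proportional to $x\mapsto\prod_{l\ge1}J^u(f^{-l}y)/J^u(f^{-l}x)$, where $J^u=|\det Df|_{E^u}|$. The plaques and these densities are smooth and depend continuously on $y$. Their derivatives are bounded uniformly for $f$ in a compact subset of $\PH(U)$.
\end{itemize}

In \S\ref{random} we construct a random volume preserving diffeomorphism $\Psi$. We say that a property holds for \emph{almost every} map in an open set $\mathcal O\subset\Diff(M)$ if it holds on a Borel set $\mathcal G\subset\mathcal O$ such that
\[
\Prob(\Psi\circ f\in\mathcal O\setminus\mathcal G)=0\qquad\mbox{for every } f\in\Diff(M)\,.
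\]
This is prevalence \cite{HSY}, with composition in place of addition. The identity lies in the support of the law of $\Psi$. So $\mathcal G$ is $C^\infty$ dense in $\mathcal O$, and its volume preserving elements are dense among those of $\mathcal O$.

\begin{remark}
Besides all maps with $d_u\ge2$, the open set $\{s(f)>1\}$ contains a $C^1$ neighbourhood of the time-one map of any Anosov flow. It also contains $(x,y)\mapsto(A^lx,G_x(y))$ for large $l$, where $A$ is a hyperbolic toral automorphism and $G_x$ is \emph{any} smooth family of diffeomorphisms of a closed manifold. For instance, $G_0$ may have persistent homoclinic tangencies. The nonuniformly hyperbolic maps which Berger and Carrasco \cite{BC} derived from the standard map are also included.
\end{remark}

\subsection{The random diffeomorphism}\label{random}

Choose a finite atlas $\{\iota\}$ in which $m$ is Lebesgue measure, with a subordinate partition of unity $\{\pi_\iota\}$. Choose $0\le\beta_0\in C_c^\infty((-1,1)^d)$ whose integer translates sum to $1$, and a large integer $k_0$. A \emph{cell} $c$ of \emph{level} $k\ge k_0$ is a coordinate system $\iota_c=2^k\iota-p$, with $p\in\mathbb Z^d$, such that $\pi_c=\pi_\iota\cdot\beta_0\circ\iota_c$ is not identically zero. Put $Q_c=\iota_c^{-1}([-4,4]^d)$. There are $O(2^{kd})$ cells of level $k$. Their functions $\pi_c$ sum to $1$. Their sets $Q_c$ have bounded multiplicity, and diameter less than $\ell_k/2$, where $\ell_k=C_02^{-k}$.

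For $v\in\real^d$, let $Y_v$ be a smooth divergence free vector field, linear in $v$, supported in $(-3,3)^d$ and equal to $v$ on $[-2,2]^d$. Let $\Psi_{c,v}$ be its time $2^{-k^2}$ map, read in the coordinates $\iota_c$. Let the $v_c$ be independent, with a common smooth density $\varrho$ supported in the unit ball and positive at $0$. List the cells $c_1,c_2,\ldots$ by increasing level, and set
\[
\Psi=\lim_{l\to\infty}\Psi_{c_l,v_{c_l}}\circ\cdots\circ\Psi_{c_1,v_{c_1}}\,.
\]
The $C^R$ distances of the factors of level $k$ to the identity sum to $O(2^{k(d+R)-k^2})$. So the limit exists in $\Diff(M)$, uniformly in the $v_c$. It ranges in a compact set, which is as close to the identity as we wish if $k_0$ is large.

Let $g=\Psi\circ f$ and $x_l=g^l(x)$. We write $\E_c$ for integration in $v_c$, all other variables being fixed.

\begin{lemma}\label{cell}
Let $c$ have level $k$, and let $g_0$ be the map obtained from $g$ by setting $v_c=0$. Then $g(y)=g_0(y)$ as soon as one of these points is outside $Q_c$. Moreover, there is a kernel $p_c\ge0$ on $M\times M$, independent of $v_c$, with $\|p_c(\cdot,z)\|_{C^R}\le2^{C_Rk^2}$ for all $R$, which has the following property. Let $1\le j\le n$. Let $\Theta$ be a bounded Borel function on $M^n$, which vanishes when its $j$th variable and some other variable both lie in $Q_c$. Then
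\[
\E_c\bigl[\pi_c(x_j)\Theta(x_1,\ldots,x_n)\bigr]=\int p_c(g_0^jx,z)\,\Theta(g_0x,\ldots,g_0^{j-1}x,z,g_0z,\ldots,g_0^{n-j}z)\,dm(z)\,.
\]
\end{lemma}

\begin{proof}
Let $A$ be the composition of the factors which come after $c$. It moves points by $o(2^{-k})$. We have $g=\tilde\Psi\circ g_0$, where $\tilde\Psi=A\Psi_{c,v_c}A^{-1}$ is supported in $Q_c$. This gives the first claim. In the coordinates $\tilde\iota=\iota_c\circ A^{-1}$, the map $\tilde\Psi^{-1}$ is the translation by $-2^{-k^2}v_c$ on $\supp\pi_c$. So the law of $z=\tilde\Psi(y)$, multiplied by $\pi_c$, has density
\[
p_c(y,z)=\pi_c(z)\,2^{dk^2}\varrho\bigl(2^{k^2}(\tilde\iota z-\tilde\iota y)\bigr)\,|\det D\tilde\iota(z)|\,.
\]
Now compare $(x_1,\ldots,x_n)$ with the sequence in the right-hand side, for $z=\tilde\Psi(g_0^jx)$. If $\pi_c\Theta$ is nonzero at one of them, only its $j$th term lies in $Q_c$. The two sequences then coincide, by the first claim.
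\end{proof}

\subsection{Charts, waves, and regular measures}\label{local}

Fix $f_*\in\PH(U)$, constants as in \eqref{ph}, and $\kappa\in(\sigma,\lambda)$. Use adapted norms on $E^u$ and $E^{cs}$, and replace $U$ by $f_*^l(U)$ for a large $l$. (Maps near $f_*$ send the old set into the new one in $l+1$ steps, so this is harmless.) We find $\sigma_0<\sigma$, $\lambda_0>\lambda$, and, for any $\epsilon_0>0$, an open neighbourhood $\VV$ of $f_*$ and finitely many charts
$\tau_i:V_i\to\real^{d_u}\times\real^{d-d_u}$ covering $\overline U$, with images in the unit ball, such that the following holds for $g\in\VV$.
\begin{itemize}
\item Each derivative $D(\tau_{i'}g\tau_i^{-1})$ is $\epsilon_0$-close to a block diagonal matrix $(A^u,A^{cs})$ with $\|(A^u)^{-1}\|\le\lambda_0^{-1}$ and $\|A^{cs}\|\le\sigma_0$. We take $\epsilon_0$ small. Then the cones $\{|z^{cs}|\le\theta|z^u|\}$, for $1/8\le\theta\le4$, are preserved, and $|z^u|$ is expanded in them by at least $\lambda$.
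\item Over $U$, the Jacobian of $g^n$ on a $d_u$-plane in these cones is at least $C^{-1}J^n$.
\item There are real functions $\chi_i\in C_c^\infty(V_i\cap U)$ with $\sum\chi_i^2=1$ on a fixed open set $U_1\supset g(\overline U)$.
\end{itemize}
We omit $\tau_i$ from the notation. Countably many such data suffice to provide, for each $g\in\PH(U)$ and each $s<s(g)$, a choice with $g\in\VV$ and $s<\log J/(2\log\kappa)$. It is therefore enough to work in one $\VV$.

Suppose that $g=\Psi\circ f\in\VV$. Then $g$ stays in $\VV$ when the variables of high enough level are changed arbitrarily. In proving a statement about almost every $g\in\VV$, we may thus condition on finitely many levels. \emph{We assume in such proofs that $g$ lies in a fixed compact subset of $\VV$ for all values of the remaining variables.} Constants are uniform over this subset, which also contains the maps $g_0$ of Lemma~\ref{cell}.

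Choose smooth even functions $a_N,a'_N\ge0$ on $\real^d$, with compact support, such that $\sum_{N\ge0}(a_N+a'_N)=1$. We require $a'_0=0$, and $a_N(\xi)=a_1(e^{1-N}\xi)$, $a'_N(\xi)=a'_1(e^{1-N}\xi)$ for $N\ge1$, where
\[
\supp a_1\subset\{|\xi^u|\le2|\xi^{cs}|\}\setminus\{0\}\,,\qquad\supp a'_1\subset\{|\xi^{cs}|\le|\xi^u|\}\setminus\{0\}\,.
\]
The Fourier multiplier $a_N(D)$ is the convolution with a Schwartz function $\check a_N$. For a function $u$ on $M$, put
\begin{gather*}
\|u\|_N=\max_i\|a_N(D)(\chi_iu)\|_\infty\,,\qquad\|u\|'_N=\max_i\|a'_N(D)(\chi_iu)\|_\infty\,,\\
\langle u\rangle_N=\|u\|_N+e^{-N}\|u\|'_N\,,\qquad\Delta_Nu=\sum_i\chi_i\,(a_N+a'_N)(D)(\chi_iu)\,.
\end{gather*}
If $u$ is smooth, then $u=\sum_N\Delta_Nu$ on $U_1$. Two times are attached to the frequency $e^N$:
\[
N_0=\lceil N/\log\lambda\rceil\,,\qquad N_1=\lfloor N/\log\kappa\rfloor\,.
\]
A \emph{wave of order $N$} is a function $\psi=\chi_i\tilde\psi$, where $\|\tilde\psi\|_{L^1}\le1$ and the Fourier transform of $\tilde\psi$ is supported in $\supp a_N$.

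A family of complex measures on a bounded subset of $\real^d$ is \emph{regular} if their masses are bounded and their Fourier transforms are uniformly $O(|\eta|^{-R})$, for every $R$, on the cone $\{|\eta^{cs}|\le\frac32|\eta^u|\}$. For such a family,
\begin{equation}\label{offcone}
|\nu(v)|\le C_Re^{-RN}\|v\|_\infty\qquad\mbox{if the spectrum of $v$ lies in }\supp a'_N\,.
\end{equation}
Indeed, apply to $\nu$ a slightly enlarged version of $a'_N(D)$. The result has $L^1$ norm $O(e^{-RN})$, by the Fourier decay on a large ball, and by the decay of the kernel outside it. A family of measures $\nu$ on $U_1$ is regular if the families $\chi_i\nu$ are. In that case
\begin{equation}\label{pairing}
|\nu(\Delta_Nu)|\le C\langle u\rangle_N\,.
\end{equation}

A \emph{leaf} is the graph of a $C^2$ map $\gamma:\real^{d_u}\to\real^{d-d_u}$ with $\|D\gamma\|\le1/2$. We denote by $m_\gamma$ the lift of Lebesgue measure to this graph. A \emph{smooth family of leaf measures} is a family of measures $\varphi\,m_\gamma$, with $\varphi$ supported in the unit ball of $\real^{d_u}$, such that $\gamma$ and $\varphi$ are bounded in every $C^R$. It is regular, by nonstationary phase. The bundle $E^u$ has slope at most $1/8$, so (U2) and a partition of unity give the following.
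\begin{itemize}
\item[(U3)] Let $\nu$ be a $u$-state of $g\in\VV$, or of an iterate of $g$. Let $H$ be a diffeomorphism $C^1$ close to the identity, and let $\beta$ be a smooth function supported in $\supp\chi_i$. Then $\beta\cdot H_*\nu$ is an average over a smooth family of leaf measures. The bounds are uniform when $g,H,\beta$ range in compact sets.
\end{itemize}

The next lemma is deterministic. It is proved in the appendix.

\begin{lemma}\label{phase}
{\rm(a)} For each $A>0$ there are $R$ and $C$ such that, for every wave $\psi$ of order $N$, every $0\le j\le N_1$, and every smooth function $H$ on $M^{j+1}$,
\[
\Bigl|\int\psi(x)H(x,gx,\ldots,g^jx)\,dx\Bigr|\le Ce^{-AN}\|H\|_{C^R}\,.
\]
Here $\|H\|_{C^R}$ is the sum of the suprema of the partial derivatives of order at most $R$.

{\rm(b)} Fix $\beta\in C^\infty(M)$ and a Schwartz function $\psi_0$. The measures
\[
\beta\cdot g^n_*\bigl(\chi_i(x)\,e^{Nd}\psi_0(e^N(x-y))\,dx\bigr)\,,\qquad y\in\real^d,\ N\ge0,\ n\ge1,\ \sigma^n\ge e^N,
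\]
form a regular family.
\end{lemma}

Lemmas~\ref{cell} and~\ref{phase} combine as follows. Let $c$ have level $\lfloor N^{1/3}\rfloor$, and let $j\le N_1$. Let $\Theta$ be as in Lemma~\ref{cell}, and assume that, as a function of its first $j-1$ variables, it has $C^R$ norm $e^{o(N)}$ for each $R$. Then, for every wave $\psi$ of order $N$ and every $A$,
\begin{equation}\label{ibp}
\Bigl|\E_c\int\psi(x)\,\pi_c(x_j)\,\Theta(x_1,\ldots,x_n)\,dx\Bigr|\le C_Ae^{-AN}\,.
\end{equation}
To see this, fix $z$ in Lemma~\ref{cell} and apply Lemma~\ref{phase}(a) to $g_0$. No smoothness is needed in the variables $x_j,\ldots,x_n$.

\subsection{Close returns}

Fix a level $k$, a finite set $Y\subset M$, and a finite sequence $x_1,x_2,\ldots$ in $M$. An index $j$ is \emph{isolated} if $d(x_j,x_l)>\ell_k$ for all $l\ne j$. It is \emph{old} if $x_j$ is within $2\ell_k$ of $Y\cup\{x_1,\ldots,x_{j-1}\}$. We shall use the following remark.
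\begin{equation}\label{half}
\parbox{0.82\textwidth}{If each index in a set $I$ is old or not isolated, then there are at least $\#I/2$ old indices $j\ge\min I$.}
\end{equation}
Indeed, an index which is neither old nor isolated has a later partner within $\ell_k$, and this partner is old. Two such indices cannot share a partner, since the later of the two would be old.

We also need a smooth version of isolation. Put $\vartheta_j=\prod_{l\ne j}\vartheta(d(x_j,x_l)/\ell_k)$, where $\vartheta$ is smooth, takes values in $[0,1]$, vanishes on $[0,1/2]$, and equals $1$ on $[1,\infty)$. Then $\vartheta_j=1$ if $j$ is isolated, and $\vartheta_j=0$ if $x_j$ and another term lie in the same $Q_c$ of level $k$.

\begin{lemma}\label{returns}
There is $c_0>0$ with the following property. Let $\gamma$ be a leaf with $\|D^2\gamma\|\le A$. Let $\nu$ be the restriction of $\rho^{-d_u}m_\gamma$ to the intersection of $\supp\chi_i$ with a ball of radius $\rho$. Let $1\le n_0\le n$ with $\lambda^{-n_0}\le\rho$. If $k$ is large, $b=\lfloor c_0k\rfloor$, and $L\ge1$, then
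\[
\nu\{x:\ (g^lx)_{1\le l\le n}\mbox{ has at least $L$ old indices in }[n_0,n]\}\le\bigl(C_A\,n(n+\#Y)J^{-b}\bigr)^{\lceil L/b\rceil}.
\]
\end{lemma}

\begin{proof}
Let $B_j(x,\delta)$ be the set of $y$ in the leaf with $d(x_l,y_l)<\delta$ for $0\le l\le j$. Let $J_j(x)$ be the Jacobian of $g^j$ along the leaf. For a small fixed $\delta$, bounded distortion along discs tangent to the cones gives the usual volume lemma \cite{BR}: the measure $m_\gamma(B_j(x,\delta'))$ is comparable to $1/J_j(x)$ for $\delta/2\le\delta'\le3\delta$. These sets have diameter $O(\lambda^{-j})$, and $J_{j+b}\ge C^{-1}J^bJ_j$. Choose $c_0$ so that $4b\,\ell_k\Lip(g)^b\le\delta$ for large $k$.

Let $x$ have $L$ old indices in $[n_0,n]$. Let $j_1$ be the first one, and $j_{r+1}$ the first one which is at least $j_r+b$. This defines $j_1,\ldots,j_B$ with $B=\lceil L/b\rceil$. For each $j_r$, record an earlier index or a point of $Y$ which makes it old. There are at most $(n(n+\#Y))^B$ possible records. Let $E$ be the set of points with a given record, and put
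\[
W_j=m_\gamma\Bigl(\bigcup_{x\in E}B_j(x,\delta)\Bigr)\,.
\]
Then $W_j$ is nonincreasing, $m_\gamma(E)\le W_j$, and $W_{n_0}\le C\rho^{d_u}$. It suffices to show that $W_{j+b}\le CJ^{-b}W_j$ for each $j=j_r$.

Take $x,y\in E$ with $y\in B_j(x,\delta)$. If the record at $j$ is an index $j'<j$, then
\[
d(x_{j+l},y_{j+l})\le d(x_{j'+l},y_{j'+l})+4\ell_k\Lip(g)^b\,,\qquad1\le l\le b\,.
\]
If it is a point of $Y$, the same holds without the first term on the right. By induction on $l$, we get $y\in B_{j+b}(x,2\delta)$. Now let $S$ be a maximal $(j,\delta)$-separated subset of $E$. The sets $B_j(x,\delta/2)$, $x\in S$, are disjoint, so $\sum_S1/J_j(x)\le CW_j$. The sets $B_{j+b}(x,3\delta)$, $x\in S$, cover the union which defines $W_{j+b}$. Hence $W_{j+b}\le CJ^{-b}\sum_S1/J_j(x)$.
\end{proof}

\subsection{Loss of memory}

In the following estimate, the observable $h$ may depend on $g$.

\begin{proposition}[Loss of memory]\label{memory}
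There is $c_1>0$ such that, for almost every $g\in\VV$, all large $N$, all $N_1\le n\le N^2$, and all Lipschitz functions $h$,
\[
\|h\circ g^n\|_N\le e^{-N^{1/9}}\|h\|_\infty+Ce^{-c_1n}\Lip(h)\,.
\]
\end{proposition}

\begin{proof}
We would like to apply \eqref{ibp} at time $j=N_0$. The difficulty is that the worst observable depends on the variable $v_c$ which is integrated. We show that this dependence is weak, using a second, coarser cell visited at a later time. Put
\[
j=N_0\,,\qquad k=\lfloor N^{1/3}\rfloor\,,\qquad k'=\lfloor N^{1/7}\rfloor\,,\qquad\epsilon=e^{-N^{1/8}}\,.
\]
Since $\kappa<\lambda$, there is $c_2>0$ with $n-j\ge c_2n$ for $n\ge N_1$ and large $N$. Set $c_1=c_2\log J/(8d)$.

\smallskip
{\bf Step I.}
Fix $i$, $n$, and $y\in\real^d$. Let $\psi$ be the wave $\chi_i(x)\check a_N(y-x)/\|\check a_N\|_{L^1}$, and let $\nu=|\psi|\,dx$. The mass of $\nu$ is at most $1$. Since $\check a_1$ decays rapidly, $\nu$ is bounded by a constant times an average of measures as in Lemma~\ref{returns}, with horizontal leaves and $\rho\ge e^{-N}$. So that lemma applies to $\nu$, with $n_0=j$.

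Fix a partition of $M$ into $O(e^{c_1dn})$ Borel sets $Z$ of diameter at most $e^{-c_1n}$. Let $Z(x)$ be the atom which contains $x_n$. With the convention $0/0=0$, put
\[
F(Z)=\int_{Z(x)=Z}\psi\,dx\,,\quad P(Z)=\nu\{Z(x)=Z\}\,,\quad H=F/P\,,\quad\Phi=\sum_ZF(Z)H(Z)\,.
\]
Then $|H|\le1$ and $\sum_Z|F(Z)|\le\Phi^{1/2}$. We shall prove that, for large $N$,
\begin{equation}\label{tilt}
\E[\Phi e^{\theta\Phi}]\le C\epsilon^{1/3}\,\E[e^{\theta\Phi}]\,,\qquad0\le\theta\le\epsilon^{-2/3}\,.
\end{equation}
This implies the proposition. Indeed, integration in $\theta$ gives $\log\E e^{\theta\Phi}\le C\epsilon^{1/3}\theta$, whence $\Prob(\Phi>\epsilon^{1/4})\le\exp(-\epsilon^{-1/3})$. This bound is summable over $N$, $n$, $i$, and $y$ in an $e^{-2N}$-net of the ball of radius $2$. For any other $y$, the wave is within $O(e^{-N})$ in $L^1$ either of a wave of the net or of zero. Finally,
$|\int\psi\cdot h\circ g^n\,dx|\le\Phi^{1/2}\|h\|_\infty+e^{-c_1n}\Lip(h)$, and we conclude by Borel--Cantelli.

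For a cell $c$, define $F^c,P^c,H^c,\Phi^c$ in the same way, keeping only those $x$ for which $x_1,\ldots,x_n$ avoid $Q_c$. Put $R_c=P-P^c$ and $r_c=\sum_ZR_c(Z)$. By Lemma~\ref{cell}, none of $F^c,P^c,H^c,\Phi^c,r_c$ depends on $v_c$. Since $|F-F^c|\le R_c$, we have
\begin{equation}\label{stable}
|H-H^c|\le2R_c/P\,,\qquad|\Phi-\Phi^c|\le3r_c\,.
\end{equation}
Put $w=e^{\theta\Phi}$ and $w^c=e^{\theta\Phi^c}\mathbf 1_{r_c\le\epsilon}$. Then $w^c$ does not depend on $v_c$, and
\begin{equation}\label{weights}
w^c\le2w\,,\qquad|w-w^c|\le C\epsilon^{1/3}w\quad\mbox{if }r_c\le\epsilon\,.
\end{equation}
Call $c$ \emph{negligible for $Z$} if $r_c\le\epsilon$ and $R_c(Z)\le\epsilon P(Z)$. An orbit of length $n$ meets $O(n)$ sets $Q_c$ of a given level. So, for each $Z$, only $O(n/\epsilon)$ cells of that level fail to be negligible.

\smallskip
{\bf Step II.}
We work at level $k'$, with $g$ fixed. Let $Y_Z$ consist of one point of $Q_{c'}$ for each cell $c'$ which is not negligible for $Z$. Call $j'\in(j,n]$ \emph{free} for $x$ if it is isolated and is not old with respect to $Y_{Z(x)}$. If $j'$ is free and $\pi_{c'}(x_{j'})>0$, then $c'$ is negligible for $Z(x)$, and no other $x_l$ lies in $Q_{c'}$.

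A point with no free index has at least $(n-j)/2$ old indices in $(j,n]$, by \eqref{half}. Apply Lemma~\ref{returns} to each $Y_Z$, noting that $\log(n^2/\epsilon)=o(k')$, and sum over $Z$. The points with no free index have measure at most
\[
Ce^{c_1dn}J^{-(n-j)/4}\le Ce^{-c_1dn}\le\epsilon\,.
\]

\smallskip
{\bf Step III.}
Let $D$ be the set of $x$ such that $x_j\in Q_c$ for some cell $c$ of level $k$ with $R_c(Z(x))>2\epsilon P(Z(x))$. We claim that
\begin{equation}\label{forget}
\E[w\,\nu(D)]\le2\epsilon\,\E w\,.
\end{equation}
For $c'$ of level $k'$, let $R_c^{c'}(Z)$ be the $\nu$-measure of the set of points whose orbit meets $Q_c$, avoids $Q_{c'}$, and ends in $Z$. Let $\YY^{c'}(Z)$ be the union of the sets $Q_c$ of level $k$ with $R_c^{c'}(Z)>\epsilon P^{c'}(Z)$. It is a union of $O(n/\epsilon)$ such sets, and it does not depend on $v_{c'}$.

Let $x\in D$, and let $c'$ be negligible for $Z=Z(x)$. For the cell $c$ in the definition of $D$, we have $R_c^{c'}(Z)\ge R_c(Z)-R_{c'}(Z)>\epsilon P^{c'}(Z)$. Thus $x_j\in\YY^{c'}(Z)$. By Step II and \eqref{weights},
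\[
w\,\nu(D)\le\epsilon w+2\sum_{j<j'\le n}\sum_{c'}w^{c'}\int\pi_{c'}(x_{j'})\,\mathbf 1\{x_l\notin Q_{c'}\ \forall l\ne j'\}\,\mathbf 1\{x_j\in\YY^{c'}(Z(x))\}\,d\nu\,.
\]
Apply $\E_{c'}$ to the integral, using Lemma~\ref{cell} at time $j'$. In the resulting formula, $x_j$ becomes $g_0^jx$, which depends only on $x$. The atom $Z(x)$ becomes the atom containing $g_0^{n-j'}z$, which depends only on $z$. For fixed $z$, we bound $p_{c'}$ by $2^{Ck'^2}$ and apply Lemma~\ref{returns} to $g_0$, at level $k$, with $L=1$. The result is at most $2^{Ck'^2}Cn^2\epsilon^{-1}J^{-c_0k}$. There are $O(n2^{k'd})$ pairs $(j',c')$, and $\E w^{c'}\le2\E w$. Since $k'^2+\log(n/\epsilon)=o(k)$, this proves \eqref{forget}.

\smallskip
{\bf Step IV.}
We now work at level $k$. We have $w\Phi=\int\psi(x)\,wH(Z(x))\,dx$. Compare $wH(Z(x))$ with
\[
G(x)=\sum_cw^c\,\pi_c(x_j)\,\vartheta_j\,H^c(Z(x))\,.
\]
Both are bounded by $2w$. Let $D'$ be the set of $x$ such that $j$ is not isolated, or $x_j$ lies in some $Q_c$ with $r_c>\epsilon$. By \eqref{half} and Lemma~\ref{returns}, we have $\nu(D')\le Cn^2\epsilon^{-1}J^{-c_0k}\le\epsilon$. Outside $D\cup D'$, the bounds \eqref{stable} and \eqref{weights} give $|wH(Z(x))-G(x)|\le C\epsilon^{1/3}w$. With \eqref{forget}, we obtain
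\[
\E[w\Phi]\le C\epsilon^{1/3}\E w+\Bigl|\E\int\psi\,G\,dx\Bigr|\,.
\]
Neither $w^c$ nor $H^c$ depends on $v_c$, and $H^c(Z(x))$ is a function of $x_n$. So \eqref{ibp} applies to each of the $O(2^{kd})$ terms of $G$, and the last term is at most $Ce^{-N}\E w$. This proves \eqref{tilt}.
\end{proof}

\section{Mixing via a renewal inequality}\label{srb}

For $r=1,2$, put $\|u\|_{(r)}=\sup_Ne^{rN^{1/10}}\langle u\rangle_N$. By \eqref{pairing}, we have $|\nu(u)|\le C\|u\|_{(1)}$ for smooth $u$, uniformly on any regular family. The estimate \eqref{rate} below is what we need in Section~\ref{resp}.

\begin{theorem}\label{mixing}
Almost every $f\in\PH(U)$ has finitely many ergodic $u$-states. They have pairwise disjoint supports, they are the SRB measures of $f$, and their basins cover almost all of $U$. There is $p\ge1$ such that the same is true for $f^p$, and such that (in the setting of \S\ref{local})
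\begin{equation}\label{rate}
\|\phi\circ f^n\|_{(1)}=O(e^{-n^{1/50}})
\end{equation}
for every smooth $\phi$ which has zero mean for all $u$-states of $f^p$.
\end{theorem}

\begin{proof}
Let $f\in\VV$ satisfy the conclusion of Proposition~\ref{memory}, and put $Tu=u\circ f$. Lemma~\ref{renewal} below provides a seminorm $|\cdot|_*$ on $C^\infty(M,\mathbb C)$ with the following properties. We have $|Tu|_*\le|u|_*\le C\|u\|_{(1)}$. The unit ball of $\|\cdot\|_{(1)}$ is totally bounded for $|\cdot|_*$. Finally, $[u]=\sup_n\|T^nu\|_{(2)}$ is finite, and
\begin{equation}\label{LY}
\|T^lu\|_{(1)}\le C_1|u|_*+Ce^{-l^{1/21}}[u]\,.
\end{equation}

{\bf Step I.}
Let $\NN$ be the kernel of the seminorm $\lim_n|T^nu|_*$. Then $T$ is an isometry of $C^\infty/\NN$. Take a finite $1/2$-separated subset of the unit ball of this quotient. By \eqref{LY}, a high iterate of $T$ sends representatives of its elements into $\{\|u\|_{(1)}\le2C_1\}$, where they are $1/2$-separated for $|\cdot|_*$. So the cardinality of the subset is bounded, and $C^\infty/\NN$ has finite dimension $r$.

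By total boundedness, there is $n_1$ with $C_1|T^{n_1}u|_*\le\frac12\|u\|_{(1)}$ for all $u\in\NN$. For these $u$, \eqref{LY} gives
\[
\|T^{l+n_1}u\|_{(1)}\le\tfrac12\|u\|_{(1)}+Ce^{-l^{1/21}}[u]\,.
\]
Iterating this about $\sqrt n$ times, with $l=\lfloor\sqrt n\rfloor$, proves \eqref{rate} for $\phi\in\NN$.

\smallskip
{\bf Step II.}
An isometry of a finite-dimensional space is diagonalisable. So there is a basis $\phi_1,\ldots,\phi_r$ modulo $\NN$ with $T\phi_a-\zeta_a\phi_a\in\NN$ and $|\zeta_a|=1$. By Step I, the sequence $h_{a,n}=\zeta_a^{-n}T^n\phi_a$ is Cauchy for $\|\cdot\|_{(1)}$. Thus $\nu(h_{a,n})$ converges uniformly on regular families. In particular, $h_{a,n}$ has a weak-$*$ limit $h_a\in L^\infty(U_1)$, and $Th_a=\zeta_ah_a$. A Cauchy sequence which tends to $0$ weakly tends to $0$ for $\|\cdot\|_{(1)}$. Hence the $h_a$ are linearly independent. Let $\AAA$ be their span, and let $\Pi:C^\infty\to\AAA$ be the linear map with kernel $\NN$ and $\Pi\phi_a=h_a$.

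We show that $\AAA$ is an algebra. Let $n\to\infty$ along a sequence for which all $\zeta_a^n\to1$. Then, in the weak-$*$ sense, $T^n\phi\to\Pi\phi$ for smooth $\phi$, and $T^n(\phi_ah_b)\to h_ah_b$. For $\rho\in C_c^\infty(U_1)$, the measures $\phi_a\cdot f^n_*(\rho m)$ form a regular family, by Lemma~\ref{phase}(b). So $\int\rho\,T^n(\phi_a(h_b-h_{b,l}))\,dm\to0$ as $l\to\infty$, uniformly in $n$. It follows that $h_ah_b$ is the limit of $\Pi(\phi_ah_{b,l})$ as distributions, so $h_ah_b\in\AAA$.

A finite-dimensional subalgebra of $L^\infty$ containing $1$ is spanned by the indicator functions of a finite partition. The automorphism $T$ of $\AAA$ permutes them. Hence there is $p$ with $\zeta_a^p=1$ for all $a$. Put $F=f^p$. For smooth $\phi$, we now know that $\nu(\phi\circ F^n)$ converges uniformly on regular families, and that $\phi\circ F^n\to\Pi\phi$ weakly.

Every $u$-state of $F$ is invariant and regular, so it vanishes on $\NN$. Conversely, if $\phi$ has zero mean for all of them, then $\Pi\phi=0$ by (U1). This proves \eqref{rate}. Distinct ergodic measures are linearly independent, so $F$ has exactly $r$ ergodic $u$-states $\mu^1,\ldots,\mu^r$.

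\smallskip
{\bf Step III.}
Let $x\in\Lambda_f$, and let $\beta\ge0$ be a smooth function with small support and $\beta(x)>0$. For $y\in\Lambda_f$ near $x$, let $\nu_y$ be the probability measure on the plaque of $y$ whose density is proportional to $\beta$ times the density in (U2). This family is regular and weakly continuous in $y$. Hence $\nu_y^\infty=\lim_nF^n_*\nu_y$ is continuous in $y$. By Birkhoff's theorem, $\nu_y^\infty=\mu^a$ for $\mu^a$-almost every $y$ near $x$. So $\nu_x^\infty=\mu^a$ if $x\in\supp\mu^a$. The supports are therefore disjoint.

Take $0\le\rho\in C_c^\infty(U_1)$. If a smooth $\phi\ge0$ vanishes on all the supports, then $\sum_n\int\rho\cdot\phi\circ F^n\,dm<\infty$. So almost every $F$-orbit in $U_1$ converges to the union of the supports, and thus to one of them. Next, for real $\phi\in\NN$, the regularity of the measures $\phi\cdot F^l_*(\rho m)$ gives
\[
\Bigl|\int\rho\cdot\phi\circ F^l\cdot\phi\circ F^{l+n}\,dm\Bigr|\le Ce^{-n^{1/50}}\,.
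\]
The $n$th Birkhoff average of $\phi$ is thus $O(n^{-1/2})$ in $L^2(\rho m)$. It tends to $0$ almost everywhere along the squares, and hence along all integers. Any smooth $\phi$ is the sum of an element of $\NN$ and of a function equal to $\mu^a(\phi)$ near each $\supp\mu^a$. Therefore almost every point of $U_1$, and so of $U$, lies in the basin $B_a$ of some $\mu^a$. Then $\Pi\phi=\sum_a\mu^a(\phi)\mathbf 1_{B_a}$. Since $\Pi$ has rank $r$, each $B_a$ has positive volume.

Finally, $f$ permutes the $\mu^a$, and the ergodic $u$-states of $f$ are the averages over the cycles of this permutation. This gives the statements about $f$.
\end{proof}

It remains to prove \eqref{LY}. This is where Proposition~\ref{memory} is used. Fix an integer $L\ge\max(3/c_1,1/\log\sigma)$, and put
\[
|u|_*=\sup\{\|T^lu\|_N+\|T^lu\|'_N:\ N\ge0,\ l>LN\}\,.
\]

\begin{lemma}\label{renewal}
If $f$ satisfies the conclusion of Proposition~\ref{memory}, then $|\cdot|_*$ has the properties listed at the beginning of the proof of Theorem~\ref{mixing}.
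\end{lemma}

\begin{proof}
Clearly $|Tu|_*\le|u|_*$. Lemma~\ref{phase}(b) and \eqref{pairing} give $|u|_*\le C\sum_N\langle u\rangle_N$. On the unit ball of $\|\cdot\|_{(1)}$, the tails of this series are uniformly small. Also, the $\chi_iu$ form a bounded set of compactly supported distributions, so each of their frequency pieces ranges in a precompact subset of $L^\infty$. This gives total boundedness.

Put $M_N(u)=\sum_{N'\le2N}(\|u\|_{N'}+\|u\|'_{N'})$ and $h=\sum_{N'\le2N}\Delta_{N'}u$. Then $\|h\|_\infty\le CM_N(u)$ and $\Lip(h)\le Ce^{2N}M_N(u)$. Apply Proposition~\ref{memory} to $h$, with $n=LN$. Apply Lemma~\ref{phase}(b) and \eqref{pairing} to $u-h$. We get, for large $N$,
\[
\|T^{LN}u\|_N\le Ce^{-N^{1/9}}M_N(u)+C\sum_{N'>2N}\langle u\rangle_{N'}\,.
\]
So there is $N_*\ge1$ such that, for $N\ge N_*$ and $r=1,2$,
\begin{equation}\label{step}
e^{rN^{1/10}}\|T^{LN}u\|_N\le N^{-1}M_N(u)+\tfrac12\|u\|_{(r)}\,.
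\end{equation}

Fix a smooth $u$. If $n<LN$, then $\|T^nu\|_N\le C_ue^{-N^{1/9}}$. This follows from Lemma~\ref{phase}(a) if $n\le N_1$, and from Proposition~\ref{memory} otherwise. If $n\ge LN$ and $N\ge N_*$, we apply \eqref{step} to $T^{n-LN}u$, using $M_N\le CN\|u\|_\infty$. The terms with $N<N_*$, and the terms $e^{-N}\|T^nu\|'_N$, are controlled by $\|u\|_\infty$. Thus
$\|T^nu\|_{(2)}\le C_u+\frac12\max_{l<n}\|T^lu\|_{(2)}$, and $[u]<\infty$.

Now let $\bar N\ge N_*$ and $l>3L\bar N$. The frequencies $N>\bar N$ contribute at most $e^{-\bar N^{1/10}}[u]$ to $\|T^lu\|_{(1)}$. For $N\le\bar N$, the definition of $|\cdot|_*$ gives $\|T^lu\|_N+\|T^lu\|'_N\le|u|_*$ and $M_N(T^{l-LN}u)\le(2N+1)|u|_*$. Hence \eqref{step} yields
\[
\|T^lu\|_{(1)}\le C|u|_*+e^{-\bar N^{1/10}}[u]+\tfrac12\max_{l-L\bar N\le l'<l}\|T^{l'}u\|_{(1)}\,.
\]
For large $l$, take $\bar N=\lfloor\sqrt{l/(5L)}\rfloor$ and iterate $\bar N$ times. This proves \eqref{LY}.
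\end{proof}

\section{The linear response formula}\label{resp}

The maps $f_t$ in the next theorem need not be typical, and are not known to have SRB measures. We therefore allow any $u$-state of $f_t$. By (U1), this includes all its SRB measures, and all limits of time averages of the volume on $U$.

\begin{theorem}\label{main}
The following holds for almost every $f\in\PH(U)$. Let $\mu$ be an SRB measure of $f$, and let $K$ be a compact set disjoint from the supports of the other SRB measures of $f$. (If $\mu$ is the only one, take $K=M$.) Let $f_t$ be any smooth family of diffeomorphisms with $f_0=f$. For $t$ in a set accumulating at $0$, let $\mu_t$ be a $u$-state of $f_t$ supported in $K$. Let $\phi\in C^\infty(M)$.
\begin{itemize}
\item[(a)] For every $s<\min(1,s(f))$, we have $\mu_t(\phi)-\mu(\phi)=O(|t|^s)$.
\item[(b)] If $s(f)>1$, in particular if $\dim E^u\ge2$, then
\[
\lim_{t\to0}\frac{\mu_t(\phi)-\mu(\phi)}t=\sum_{n=0}^\infty\int X(\phi\circ f^n)\,d\mu\,,\qquad X=\partial_tf_t|_{t=0}\circ f^{-1}\,,
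\]
and the series converges absolutely.
\end{itemize}
\end{theorem}

\begin{proof}
Let $0<s<s'<\min(2,s(f))$, with $s\ne1$ and $s'$ rational. We may assume that $f\in\VV$, with $s'<\log J/(2\log\kappa)$. We may also assume that $f$ satisfies the conclusions of Theorem~\ref{mixing}, and of Lemma~\ref{sqrt} below for the exponent $s'$. Take $\phi$ real, with $\mu(\phi)=0$.

We first reduce to an observable in $\NN$. Number the ergodic $u$-states of $f^p$ so that $\mu$ is the average of the cycle $\mu^1,\ldots,\mu^{p'}$. Choose a smooth $\phi_1$ which vanishes near $K\cup\supp\mu$, with $\mu^a(\phi_1)=\mu^a(\phi)$ for $a>p'$. Choose a smooth $\beta$, constant near each $\supp\mu^a$ and zero there for $a>p'$, with $\mu^a(\beta-\beta\circ f)=\mu^a(\phi)$ for $a\le p'$. This is possible because these $p'$ numbers sum to zero. Then
\[
\phi_0=\phi-\phi_1-(\beta-\beta\circ f)\in\NN\,.
\]
Put $u_{-1}=\beta$, $u_n=\phi_0\circ f^n$ for $n\ge0$, and $H_t=f\circ f_t^{-1}$. For small $t$, we have $\mu_t(u_n)\to0$ by \eqref{rate} and (U3). Also $\mu_t(\phi_1)=0$, and $\mu_t(u\circ f)=\mu_t(u\circ H_t)$ by invariance. Summing a telescoping series gives
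\begin{equation}\label{telescope}
\mu_t(\phi)=\sum_{n\ge-1}\bigl(\mu_t(u_n)-\mu_t(u_n\circ H_t)\bigr)\,.
\end{equation}

We next claim that, on any smooth family of leaf measures, for $|\alpha|\le2$ and $n,N\ge0$,
\begin{equation}\label{leafbound}
\Bigl|\int\varphi\cdot\partial^\alpha(a_N+a'_N)(D)(\chi_iu_n)\,dm_\gamma\Bigr|\le Ce^{(|\alpha|-s)N}(n+2)^{-2}\,.
\end{equation}
If $n\le N^{100}$, the term with $a_N$ is $O(e^{(|\alpha|-s')N})$ by Lemma~\ref{sqrt}, and so is the term with $a'_N$, by \eqref{offcone}. If $n>N^{100}$, Bernstein's inequality and \eqref{rate} bound the left-hand side by $C\exp((|\alpha|+1)N-n^{1/50})$, and $n^{1/50}>N^2$. Both cases give \eqref{leafbound}.

Let $\nu$ be a $u$-state of $f_t$, with $t$ small, and let $\tau$ range in a small interval around $0$. For $l\le2$, the derivative $\partial_\tau^l\,\nu((\Delta_Nu_n)\circ H_\tau)$ is a finite sum of integrals of the functions $\partial^\alpha(a_N+a'_N)(D)(\chi_iu_n)$, with $|\alpha|\le l$, against measures as in (U3). By \eqref{leafbound}, it is $O(e^{(l-s)N}(n+2)^{-2})$. Since $s\in(0,2)$ is not an integer, summation over $N$ gives
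\begin{equation}\label{holder}
\|\tau\mapsto\nu(u_n\circ H_\tau)\|_{C^s}\le C(n+2)^{-2}\,,
\end{equation}
uniformly in $t$ and $\nu$. This is also true for $n=-1$.

For $s<1$, \eqref{telescope} and \eqref{holder} give (a). In particular, $\mu_t\to\mu$ weakly. For $s>1$, since $\partial_\tau H_\tau|_{\tau=0}=-X$, they give
\[
\mu_t(\phi)=t\sum_{n\ge-1}\mu_t(Xu_n)+O(|t|^s)\,,\qquad|\mu_t(Xu_n)|\le C(n+2)^{-2}\,.
\]
By dominated convergence, $\mu_t(\phi)/t$ tends to the absolutely convergent sum $\sum_{n\ge-1}\mu(Xu_n)$. The functions $\beta$ and $\phi-\phi_0$ are locally constant near the invariant set $\supp\mu$. So, on this set, $Xu_{-1}=0$ and $Xu_n=X(\phi\circ f^n)$ for $n\ge0$. This proves (b).
\end{proof}

The exponent $s(f)$ comes from the following lemma.

\begin{lemma}[Square-root cancellation]\label{sqrt}
Let $s<\min(2,\log J/(2\log\kappa))$. There is $R$ such that the following holds for almost every $g\in\VV$, every integer $A\ge1$, and all $N$ large enough in terms of $g$ and $A$. Let $\phi$ be a function on $M$, $\gamma$ a leaf, and $\varphi$ a function supported in the unit ball of $\real^{d_u}$, all with $C^R$ norm at most $A$. Then
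\[
\Bigl|\int\varphi\cdot\partial^\alpha a_N(D)(\chi_i\cdot\phi\circ g^n)\,dm_\gamma\Bigr|\le e^{(|\alpha|-s)N}\,,\qquad|\alpha|\le2\,,\quad0\le n\le N^{100}\,.
\]
\end{lemma}

\begin{proof}
We may take $\phi$ and $\varphi$ real. For a cube $\square\subset[-1,1]^{d_u}$, the part of the integral lying over $\square$ equals $\pm e^{|\alpha|N}I$, where
\[
I=\int\psi\cdot\phi\circ g^n\,dx\,,\qquad\psi=\chi_i\cdot\bigl(e^{-|\alpha|N}\partial^\alpha\check a_N\bigr)*(\mathbf 1_\square\,\varphi\,m_\gamma)\,.
\]
The kernel has bounded $L^1$ norm. So $\psi$ is a bounded multiple of a wave of order $N$, and Lemma~\ref{phase}(a) settles the case $n\le N_1$. Moreover, $|\psi|\,dx$ is bounded by a constant times an average of translates of $m_\gamma$, restricted to $\supp\chi_i$. So Lemma~\ref{returns} applies to this measure, with $n_0=1$. From now on, $N_1<n\le N^{100}$.

\smallskip
{\bf Step I.}
We claim that, for nonrandom data with $\|\phi\|_\infty\le1$, and each fixed integer $q\ge1$,
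\begin{equation}\label{moment}
\E\,I^{2q}\le J^{-qN_1}e^{o(N)}\,,
\end{equation}
uniformly in the data. Write $I^{2q}$ as an integral over $2q$ initial points $x^1,\ldots,x^{2q}$. Concatenate their orbits $(x^a_j)_{1\le j\le n}$ into one sequence, and consider isolation in this sequence, at level $k=\lfloor N^{1/3}\rfloor$. Order the \emph{early} indices $e=(a,j)$, that is, those with $j\le N_1$. We insert into the integral the partition of unity
\[
1=\sum_{e=(a,j)}\ \sum_c\pi_c(x^a_j)\,\vartheta_e\prod_{e'<e}(1-\vartheta_{e'})+\prod_e(1-\vartheta_e)\,.
\]

Consider the term $(e,c)$. It vanishes unless the orbits of the points $x^{a'}$, $a'\ne a$, avoid $Q_c$. By Lemma~\ref{cell}, we may replace these by their $g_0$-orbits, which do not depend on $v_c$. We fix these points and apply \eqref{ibp} to the integral in $x^a$. This is legitimate: the weight is built from $N^{O(1)}$ cutoffs at scale $\ell_k$, so its $C^R$ norms are $e^{o(N)}$. There are $e^{o(N)}$ terms $(e,c)$. Their total expectation is therefore smaller than any power of $e^{-N}$.

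Where the last term is nonzero, none of the $2qN_1$ early indices is isolated. By \eqref{half}, the numbers $L_a$ of old indices in the successive orbits satisfy $\sum_aL_a\ge qN_1$. Fix $g$ and the $L_a$. Integrate in $x^{2q}$, then in $x^{2q-1}$, and so on. At each stage, apply Lemma~\ref{returns} with $Y$ the union of the preceding orbits. Since $\log n=o(k)$, the integral in $x^a$ is at most $CJ^{-(1-o(1))L_a}$. There are at most $(n+1)^{2q}$ choices of the $L_a$, so \eqref{moment} follows.

\smallskip
{\bf Step II.}
Choose $\epsilon>0$ with $s+(d_u+2)\epsilon<\log J/(2\log\kappa)$, and take $R\ge3/\epsilon$. Partition $[-1,1]^{d_u}$ into $O(e^{\epsilon d_uN})$ cubes of side at most $e^{-\epsilon N}$. On each cube, the admissible pairs $(\gamma,\varphi)$ have an $O(e^{-3N})$-net for the supremum norm, made of $e^{O(N)}$ admissible pairs. To construct it, discretise the Taylor coefficients of order less than $R$. The function $e^{-|\alpha|N}\partial^\alpha a_N(D)(\chi_i\cdot\phi\circ g^n)$ is bounded and $O(e^N)$-Lipschitz. So passing to the nets changes the sum of the $I$ by $O(e^{-2N})$.

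Next expand $\phi=\sum_{l\ge1}\hat\phi_l\,\omega_l$ in real eigenfunctions of the Laplacian, normalised by $\|\omega_l\|_\infty=1$. If $R$ is large, then $|\hat\phi_l|\le CAl^{-3}$. The terms with $l>e^N$ contribute $O(e^{-2N})$.

We are left with $e^{O(N)}$ random variables $I$, indexed by $i$, $\alpha$, $n$, $l$, the cube, and the element of the net. By \eqref{moment}, each of them exceeds $J^{-N_1/2}e^{\epsilon N}$ in absolute value with probability at most $e^{-2q\epsilon N+o(N)}$. Take $q$ large and apply Borel--Cantelli. Almost surely, for large $N$, the sum over the cubes is at most
\[
Ce^{(d_u+1)\epsilon N}J^{-N_1/2}+Ce^{-2N}\le e^{-sN}\,.\qedhere
\]
\end{proof}

We end with the two consequences announced in the introduction.

\begin{corollary}\label{kubo}
Let $f\in\PH(M)$ preserve $m$, with $s(f)>1$, and satisfy the conclusions of Theorems~\ref{mixing} and~\ref{main}. (Such maps are $C^\infty$ dense among the volume preserving elements of $\PH(M)$ with $s(f)>1$.) For any smooth family $f_t$ through $f$, conservative or not, any $u$-states $\mu_t$ of $f_t$, and any smooth $\phi$,
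\[
\lim_{t\to0}\frac{\mu_t(\phi)-m(\phi)}t=-\sum_{n=0}^\infty\int\operatorname{div}X\cdot\phi\circ f^n\,dm\,.
\]
\end{corollary}

\begin{proof}
By (U1), $m$ is a convex combination of ergodic $u$-states. Their supports are finitely many disjoint compact sets, which cover the connected manifold $M$. So $m$ is the only $u$-state. Apply Theorem~\ref{main} with $K=M$, and integrate by parts.
\end{proof}

\begin{corollary}\label{families}
Let $(f_t)_{t\in[0,1]}$ be a smooth family of diffeomorphisms, and put $g_t=\Psi\circ f_t$. Almost surely, the following holds for Lebesgue almost every $t_0$ such that $g_{t_0}\in\PH(U)$ and $s(g_{t_0})>1$. There is a set $\Omega\ni t_0$, with $t_0$ as a density point, on which the number of SRB measures of $g_t$ is constant. They can be labelled $\mu_{a,t}$ so that, for each $a$ and each smooth $\phi$, the function $t\mapsto\mu_{a,t}(\phi)$ on $\Omega$ is differentiable at $t_0$. Its derivative is given by Ruelle's series.
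\end{corollary}

\begin{proof}
By Fubini's theorem, almost surely, Theorems~\ref{mixing} and~\ref{main} apply to $g_t$ for almost every $t$ with $g_t\in\PH(U)$. For these $t$, consider the law under $m|_U$ of the limit of the empirical measures. It depends measurably on $t$, and its atoms are the SRB measures of $g_t$. So these can be labelled measurably. By Lusin's theorem, almost all these parameters are covered by countably many compact sets $\Omega$ on which the number of SRB measures is constant, and on which each support is continuous for the Hausdorff distance. At a density point $t_0$ of $\Omega$, apply Theorem~\ref{main}, taking for $K$ a small closed neighbourhood of $\supp\mu_{a,t_0}$.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{phase}}

We use the classical description of an orbit segment by its initial centre-stable coordinate and its final unstable coordinate, in the sequence space form due to Irwin. The case $j=0$ of part (a) is immediate. For $n\ge1$, we insert $\sum_{i'}\chi_{i'}^2(g^nx)=1$ if necessary. It then suffices to study integrals over $E=\supp\chi_i\cap g^{-n}(\supp\chi_{i'})$. Put
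\[
W(x)=\bigl((\tau_{i'}g^nx)^u,\ \sigma^n(\tau_ix)^{cs}\bigr)\,,\qquad d_n(x,y)=\max_{0\le l\le n}\sigma^{n-l}d(g^lx,g^ly)\,.
\]

{\bf Step I.}
We claim that, for $x\in E$, the map $W-W(x)$ has an inverse branch $\Gamma_x$, with $\Gamma_x(0)=x$, on a ball of fixed radius. Uniformly in $n$ and $x$, it satisfies:
\begin{itemize}
\item[(i)] all derivatives of positive order of $g^l\circ\Gamma_x$ are $O(\sigma^{l-n})$, for $0\le l\le n$;
\item[(ii)] it is bi-Lipschitz for $d_n$, and its image contains a $d_n$-ball of fixed radius about $x$;
\item[(iii)] all derivatives of positive order of $\log|\det D\Gamma_x|$ are bounded.
\end{itemize}
Choose charts containing balls of fixed radius about the points $g^lx$, beginning with $\tau_i$ and ending with $\tau_{i'}$. Centre them at these points, and let $g_l$ represent $g$ in them. Give the sequences $z=(z_0,\ldots,z_n)$ the norm $\max_l\sigma^{n-l}|z_l|$. Consider
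\[
\mathcal F(z)=\bigl(z_n^u,\ \sigma^nz_0^{cs},\ (z_{l+1}-g_l(z_l))_{0\le l<n}\bigr)\,,
\]
with the same weighted norm on the last component. All the weights are at least $1$. So $\mathcal F$ has uniformly bounded derivatives of every order on a fixed ball.

If the matrices $Dg_l(0)$ are block diagonal, we invert $D\mathcal F(0)$ by solving for $z^{cs}$ forwards and for $z^u$ backwards. This gives geometric series with ratios $\sigma_0/\sigma$ and $\sigma/\lambda_0$. Hence $D\mathcal F(0)^{-1}$ is uniformly bounded if $\epsilon_0$ is small. The inverse function theorem gives $z(w)=\mathcal F^{-1}(w,0)$, and $\Gamma_x(w)=z_0(w)$ satisfies (i) and (ii).

For (iii), let the image of the horizontal plane under $Dg^l$ be the graph of $S_l(w)$. Then $S_0=0$, $\|S_l\|\le1/8$, and $S_{l+1}=\mathcal S_l(z_l,S_l)$. Here the maps $\mathcal S_l$ are uniformly smooth, with $\|\partial_S\mathcal S_l\|\le\sigma/\lambda$ for small $\epsilon_0$. By (i) and induction on $|\alpha|\ge1$,
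\[
\|\partial^\alpha S_{l+1}\|\le(\sigma/\lambda)\|\partial^\alpha S_l\|+C_\alpha\sigma^{l-n}\,,\qquad\mbox{so that}\quad\partial^\alpha S_l=O(\sigma^{l-n})\,.
\]
The matrix $DW$ is block triangular. Up to a constant, $\log|\det DW|$ is therefore the sum over $l<n$ of the logarithms of the Jacobians of $g_l$ on the graphs of $S_l$, computed in the coordinates $z^u$. These are uniformly smooth functions of $(z_l,S_l)$, which proves (iii).

\smallskip
{\bf Step II.}
Take a maximal $\delta$-separated subset $\{x_a\}$ of $E$ for $d_n$, with $\delta$ small and fixed, and write $\Gamma_a=\Gamma_{x_a}$. Transport by $\Gamma_a$ a fixed bump function of radius $O(\delta)$, to get a function $\beta_a$ equal to $1$ on the $d_n$-ball of radius $\delta$ about $x_a$. By (ii), each $\supp\beta_a$ meets a bounded number of the others. The transition maps $\Gamma_{a'}^{-1}\Gamma_a$ are translations. Using the partition of unity $\beta_a\prod_{a'<a}(1-\beta_{a'})$ and (iii), we obtain, for $G$ supported in $E$,
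\[
\int G\,dx=\sum_ap_a\int G(\Gamma_a(w))\,\varphi_a(w)\,dw\,.
\]
Here $p_a$ is the volume of $\supp\beta_a$, so $\sum p_a\le C$. The $\varphi_a$ have compact support in a fixed ball and are bounded in every $C^R$.

\smallskip
{\bf Step III.}
For (a), take $n=j$ and $\xi\in\supp a_N$, with $N\ge1$. The vector $\partial_{w^{cs}}\Gamma_a\cdot v$ has centre-stable component $\sigma^{-j}v$. Its image under $Dg^j$ has no unstable component, so it lies outside the invariant cone $\{|z^{cs}|\le4|z^u|\}$. Since $|\xi^u|\le2|\xi^{cs}|$, the phase $\xi\cdot\Gamma_a$ has gradient at least $\sigma^{-j}|\xi^{cs}|/2$. By (i), all its derivatives are $O(\sigma^{-j}|\xi|)$. Nonstationary phase gives
\[
\Bigl|\int e^{\sqrt{-1}\,\xi\cdot x}\chi_i(x)H(x,\ldots,g^jx)\,dx\Bigr|\le C_R(\sigma^je^{-N})^R\|H\|_{C^R}\le C_R(\sigma/\kappa)^{RN_1}\|H\|_{C^R}\,.
\]
Integration in $\xi$ costs a factor $Ce^{Nd}$. We get (a) by taking $R$ large.

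For (b), the phase $\eta\cdot\tau_{i'}g^n\Gamma_a$ has $w^u$-gradient $\eta^u+S_n^{\mathsf T}\eta^{cs}$. On the cone $\{|\eta^{cs}|\le\frac32|\eta^u|\}$, this has size at least $|\eta|/C$. By (i) and $\sigma^n\ge e^N$, the amplitude has $C^R$ norm at most $C_R$ times the infimum of $e^{Nd}(1+e^N|x-y|)^{-d-1}$ over $\supp\beta_a$. The sum of these infima, with weights $p_a$, is bounded. Nonstationary phase gives the required decay $O(|\eta|^{-R})$, and the masses are clearly bounded. \qed

\end{document}
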